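\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\calC}{\mathcal C}
\newcommand{\calF}{\mathcal F}
\newcommand{\calG}{\mathcal G}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ii}{\mathrm i}
\newcommand{\bn}{\mathbf n}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
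\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title{The Atiyah problem for the lamplighter group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the set of $\ell^2$-Betti numbers arising from the lamplighter group $\Gamma=\Z_2\wr\Z$. It consists of the positive integer multiples of the probabilities that a random product of integer matrices, of geometrically distributed length, has a vanishing coefficient. We deduce that the differences of these numbers form a real closed field, stable under $\exp$ and $\log$, and that every non-negative real period is itself an $\ell^2$-Betti number arising from $\Gamma$. This includes all non-negative algebraic numbers, and answers questions of Grabowski and of Ara and Claramunt. We also show that the zero-divisor problem for $\Z\Gamma$ is undecidable.
\end{abstract}

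\maketitle
\tableofcontents

\section{Introduction and statement of results}

Atiyah \cite{Ati} attached $\ell^2$-Betti numbers to a free cocompact action of a discrete group $G$ on a manifold, and asked whether they can be irrational. The question can be put in terms of $G$ alone. For a subfield $K\subseteq\C$ stable under conjugation and $A\in M_k(KG)$, let $b^{(2)}(A)$ be the von Neumann dimension of the kernel of $A$ on $\ell^2(G)^k$, see \cite{Luck}. These numbers form a semigroup $\calC(G,K)\subseteq\R^+=[0,\infty)$, which generates a group $\calG(G,K)\subseteq\R$. The \emph{Atiyah problem for $G$} is to determine $\calC(G,\Q)$.

The lamplighter group $\Gamma=\Z_2\wr\Z$ has been central to this problem since Grigorchuk and \.Zuk \cite{GZ} found that $\frac13\in\calC(\Gamma,\Q)$, see also \cite{DS}. Irrational values were first obtained, for larger groups, by Austin \cite{Aus}. Grabowski \cite{Gra14} and Pichot, Schick and \.Zuk \cite{PSZ} then realized every non-negative real number, over a group depending on the number, and Lehner and Wagner \cite{LW} found irrational algebraic values for wreath products with free groups. For $\Gamma$ itself, Grabowski \cite{Gra16} produced a transcendental value. He asked for a description of $\calC(\Gamma,\Q)$ substantially different from its definition and, as a test case, whether this set contains $\sqrt2$ \cite[Problem 4]{Gra16}.

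The strongest earlier results on $\Gamma$ that we know of are due to Ara and Claramunt. They consider the sums
\begin{equation}\label{eq-AC}
\alpha=\sum_{k\ge1}2^{-(p_0(k)+p_1(k)d_1^k+\cdots+p_n(k)d_n^k)},
\end{equation}
where the $d_i\ge2$ are integers and the $p_i$ are non-constant polynomials with non-negative integer coefficients. When $p_0$ has a linear term, they show that $q_0+q_1\alpha\in\calC(\Gamma,\Q)$ for certain non-zero rationals $q_0,q_1$ \cite[Theorem 4.5]{AC}. By means of non-commutative rational series they also place $\frac14\sqrt{2/7}$ in $\calG(\Gamma,\Q)$, and leave open whether it lies in $\calC(\Gamma,\Q)$ \cite[Subsection 4.3]{AC}.

Our main result describes the whole set.

\begin{theorem}[Theorem \ref{thm-main}]\label{thm-A}
A real number belongs to $\calC(\Gamma,\Q)$ if and only if it is a positive integer multiple of a sum
\[
\sum_{n\ge0}\frac{\#\{(a_1,\dots,a_n)\in\{1,\dots,s\}^n \mid \lambda M_{a_1}\cdots M_{a_n}\gamma=0\}}{(s+1)^{n+1}},
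\]
where $M_1,\dots,M_s$ are square integer matrices of the same size, $\lambda$ is an integer row and $\gamma$ is an integer column.
\end{theorem}

The sum is a probability. Roll a fair die with faces $0,\dots,s$ until it shows $0$, multiply the matrices indicated by the earlier rolls, and ask whether the chosen coefficient of the product vanishes. In this form the numbers can be manipulated, and they turn out to have much structure.

\begin{theorem}[Theorems \ref{thm-field} and \ref{thm-periods}]\label{thm-B}
The group $\calG(\Gamma,\Q)$ is a real closed field, stable under $\exp$ and under $\log$ of positive elements. It has a subfield $\calF$ with the same properties such that
\[
\calF\cap\R^+\subseteq\calC(\Gamma,\Q).
\]
The field $\calF$ contains all real periods in the sense of Kontsevich and Zagier, and all the numbers $\sum_{j\in S}2^{-j}$ with $S\subseteq\N$ decidable in polynomial time.
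\end{theorem}

Here and below, polynomial time refers to inputs written in binary. Thus $\sqrt2$, $\frac14\sqrt{2/7}$, $\pi$, $\zeta(3)$, $e$ and $\sum_n2^{-n!}$ are all $\ell^2$-Betti numbers arising from $\Gamma$. So is every non-negative number $q_0+q_1\alpha$ with $\alpha$ as in \eqref{eq-AC} and $q_0,q_1$ arbitrary real algebraic numbers (Corollary \ref{cor-AC}). In the other direction, not every computable real number belongs to $\calG(\Gamma,\Q)$ (Proposition \ref{prop-space}). We do not decide whether $\calC(\Gamma,\Q)$ is the entire non-negative part of $\calG(\Gamma,\Q)$, see Question \ref{q-final}.

Grabowski \cite{Gra15} proved that the vanishing of $b^{(2)}(A)$ is undecidable over $\Gamma^3$, and that the zero-divisor problem is undecidable in $\Z[\Gamma^4]$. He singled out the case of $\Gamma$ as the most interesting one left open. Theorem \ref{thm-undecidable} shows that both problems are already undecidable for $\Gamma$.

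Several ingredients come from earlier work. The reduction to random finite matrices is the method of \cite{DS,Aus,Gra14,AC}. The link with rational series is due to Ara and Claramunt \cite{AC,AC2}, and the idea of running Turing machines inside a group ring is due to Grabowski \cite{Gra14}. Section \ref{sec-fields} is close in spirit to the coin-tossing constructions of Flajolet, Pelletier and Soria \cite{FPS}, although their machines are not restricted to a single vanishing test. We use Lagrange inversion much as Fischler and Rivoal \cite{FR} do for values of $G$-functions. Another countable real closed field containing the real periods was constructed by Kaiser \cite{Kai}. The principal new step is Section \ref{sec-main}, which expresses the Betti number of an \emph{arbitrary} matrix through vanishing tests, without subtractions.

The paper is organized as follows. Section \ref{sec-prelim} collects what we need on band matrices and rational series. In Section \ref{sec-Z} we introduce a semiring $\calZ$ of real numbers and realize its elements as $\ell^2$-Betti numbers. Section \ref{sec-main} proves the converse inclusion. Theorem \ref{thm-B} is proved in Section \ref{sec-fields}, and Section \ref{sec-comp} deals with computability.

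\section{Preliminaries}\label{sec-prelim}

\subsection{The lamplighter group algebra and band matrices}

Let $\mu$ be the fair coin-tossing measure on $X=\{0,1\}^\Z$. The Fourier transform turns $A\in M_k(K\Gamma)$ into a family of operators $A_x$, $x\in X$, on $\ell^2(\Z,\C^k)$, see \cite[Section 4]{AC} or \cite{Gra16}. The families obtained are exactly those for which there is an integer $\rho\ge1$ such that the block $A_x(i,j)\in M_k(K)$ vanishes for $|i-j|>\rho$, and depends only on $i-j$ and on the \emph{window} $x_{j-\rho}\cdots x_{j+\rho}$. If $P_x$ is the orthogonal projection onto $\ker A_x$, then
\begin{equation}\label{eq-trace}
b^{(2)}(A)=\int_X\Tr P_x(i,i)\,d\mu(x)\qquad\text{for every } i\in\Z.
\end{equation}

Fix $A$ and $\rho$. For a binary word $w=x_1\cdots x_n$, let $E(w)$ be the family of those columns of $A_x$ whose window lies in $[1,n]$. These columns depend only on $w$ and are supported in $[1,n]$. The \emph{nullity} of a finite family of vectors is the dimension of its space of linear relations. We write $N(w)$ for the nullity of $E(w)$. The following is an instance of the usual F\o lner approximation \cite{DM}.

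\begin{lemma}\label{lem-folner}
We have $b^{(2)}(A)=\lim_n\frac1n\int_XN(x_1\cdots x_n)\,d\mu(x)$.
\end{lemma}

\begin{proof}
Let $Q$ be the projection onto the vectors supported in $[1,n]$. By \eqref{eq-trace}, the mean of $\Tr(QP_xQ)$ is $nb^{(2)}(A)$. The operator $QP_xQ$ is a positive contraction which fixes the relations of $E(x_1\cdots x_n)$, so
\[
N(x_1\cdots x_n)\le\Tr(QP_xQ)\le\dim Q\ker A_x.
\]
Suppose that $v\in\ker A_x$ vanishes at the first $2\rho$ and the last $2\rho$ sites of $[1,n]$. Then $A_xQv$ and $A_x(1-Q)v$ have disjoint supports, so $Qv$ is a relation of $E(x_1\cdots x_n)$. Hence $\dim Q\ker A_x\le N(x_1\cdots x_n)+4\rho k$.
\end{proof}

\subsection{Rational series and zero languages}

All alphabets are finite. A \emph{rational series} on $\Sigma$ is a function $f\colon\Sigma^*\to\Q$ of the form
\[
f(a_1\cdots a_n)=\lambda M_{a_1}\cdots M_{a_n}\gamma,
\]
with rational matrices $M_a$, a row $\lambda$ and a column $\gamma$. We call $f^{-1}(0)$ a \emph{zero language}. A \emph{rational language} is one accepted by a finite automaton.

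We use the following standard facts \cite{BR}. Examples of rational series are the characteristic function of a rational language, the number $|w|_a$ of occurrences of a letter $a$, and the value of a word read as a numeral in a fixed base. Rational series are closed under linear combinations, pointwise products, Cauchy products and composition with monoid morphisms. If $f$ is rational on $\Sigma\times Y$, then $w\mapsto\sum_{y\in Y^{|w|}}f(w,y)$ is rational on $\Sigma$, as one sees by adding matrices. Consequently $f\circ\tau$ is rational whenever $f$ is rational and $\tau$ is a \emph{transduction}, by which we mean a map computed by an unambiguous finite transducer.

\begin{lemma}\label{lem-zero}
\leavevmode
\begin{enumerate}[a),leftmargin=1cm]
\item Rational languages are zero languages. Zero languages are closed under finite unions, finite intersections and inverse images by transductions.
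\item If $f$ is a rational series and $T$ is a rational language on $\Sigma\times Y$, then the words $w$ such that $f(w,y)=0$ for all $y$ with $(w,y)\in T$ form a zero language.
\item Let $\Sigma_0$ be disjoint from $\Sigma$, and let $L_a\subseteq\Sigma^*$ be a zero language for each $a\in\Sigma_0$. Then $(\bigcup_aL_aa)^*\Sigma^*$ and $(\bigcup_aL_aa)^*$ are zero languages.
\end{enumerate}
\end{lemma}

\begin{proof}
For a) use $1-\chi_R$, $fg$, $f^2+g^2$ and $f\circ\tau$. For b) use $\sum_y\chi_T(w,y)f(w,y)^2$. For c), write $L_a=f_a^{-1}(0)$. Let $g$ be the rational series with $g(ua)=f_a(u)^2$ for $u\in\Sigma^*$, $a\in\Sigma_0$, and $g=0$ elsewhere. Form the Cauchy product of the characteristic function of $(\Sigma^*\Sigma_0)^*$, of $g$, and of the constant function $1$. Its value at $u_1a_1\cdots u_na_nu$, where $u_i,u\in\Sigma^*$ and $a_i\in\Sigma_0$, is $\sum_if_{a_i}(u_i)^2$. This gives the first language, and the second is its intersection with a rational language.
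\end{proof}

\begin{lemma}\label{lem-gram}
Let $V=\Q^r$, and attach to each $a\in\Sigma$ a finite list $C_a$ of vectors of $V\oplus V$. For $w=a_1\cdots a_n$, take copies $V_0,\dots,V_n$ of $V$ and place $C_{a_i}$ in $V_{i-1}\oplus V_i$. The Gram determinant of the resulting family in $V_0\oplus\cdots\oplus V_n$ is a rational series in $w$.
\end{lemma}

\begin{proof}
Let $(v_I)$, $I\subseteq\{1,\dots,r\}$, be the standard basis of the exterior algebra of $V$. Write the exterior product of $C_a$ as $\sum c_a(I,J)\,v_I\wedge v'_J$, where the prime refers to the second summand. The Gram determinant is the squared norm of the exterior product of the whole family, namely
\[
\sum\ \langle v_{J_n},v_{J_n'}\rangle\prod_{i=1}^nc_{a_i}(I_i,J_i)\,c_{a_i}(I'_i,J'_i)\,\langle v_{J_{i-1}}\wedge v_{I_i},\,v_{J'_{i-1}}\wedge v_{I'_i}\rangle .
\]
Here $J_0=J_0'=\emptyset$ and the sum runs over all the other indices. This is a coefficient of a product of matrices whose rows and columns are indexed by the pairs $(J,J')$.
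\end{proof}

\section{Weights of zero languages}\label{sec-Z}

A \emph{weight} is a function $p\colon\Sigma\to\C$. We extend it multiplicatively to words and put $p(L)=\sum_{w\in L}p(w)$. Letters of weight zero can always be discarded. If $p>0$ and $R$ is a rational language, then $p(R)$ is finite exactly when the weighted adjacency matrix of a trim deterministic automaton for $R$ has spectral radius less than $1$. Hence finiteness of $p(R)$ survives a small increase of $p$, and a finite $p(R)$ is rational when $p$ is.

\begin{definition}
Let $\calZ$ be the set of all numbers $p(L)$, where $p$ is a non-negative rational weight and $L$ is a zero language contained in a rational language $R$ with $p(R)<\infty$.
\end{definition}

\begin{lemma}\label{lem-Z}
\leavevmode
\begin{enumerate}[a),leftmargin=1cm]
\item If $p$ takes values in $\calZ$ and $L\subseteq R$ are as in the definition, then $p(L)\in\calZ$.
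\item The set $\calZ$ contains $\Q\cap\R^+$ and is closed under sums and products.
\item $(\calZ+\Q)\cap\R^+=\calZ$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) For each letter $a$, write $p(a)=p_a(L_a)$ with $L_a\subseteq R_a$, using new and pairwise disjoint alphabets. By removing finitely many words of $R_a\setminus L_a$, we make $p_a(R_a)$ as close to $p(a)$ as we wish. Now give the original letters weight $1$. The words $u_1a_1\cdots u_na_n$ with $u_i\in L_{a_i}$ and $a_1\cdots a_n\in L$ form a zero language, by Lemma \ref{lem-zero}, and their total weight is $p(L)$. They lie in the rational language built in the same way from the $R_a$ and $R$. This language has finite weight if the $p_a(R_a)$ are close enough to the $p(a)$.

b) Use the languages $\{a\}$, $\{a,b\}$ and $\{ab\}$, together with a).

c) Suppose that $p(L)+q>0$ with $q\in\Q$. Choose a finite $L_0\subseteq L$ with $p(L_0)+q\ge0$. Then $p(L)+q=p(L\setminus L_0)+(p(L_0)+q)\in\calZ$.
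\end{proof}

For a rational series $f$ on $\{1,\dots,s\}$, put
\[
\PP(f)=\sum_{f(w)=0}(s+1)^{-|w|-1}.
\]
Clearing denominators in $\lambda$, $M_a$ and $\gamma$ does not change the zeros of $f$. So the numbers $\PP(f)$ are the sums appearing in Theorem \ref{thm-A}.

\begin{lemma}\label{lem-normal}
The set $\calZ$ consists of the positive integer multiples of the numbers $\PP(f)$.
\end{lemma}

\begin{proof}
These multiples clearly lie in $\calZ$, and $0=\PP(1)$. Conversely, let $p(L)>0$ with $L\subseteq R$ and $p(R)<\infty$. After appending a new letter of weight $1$ to all words, we may assume that $R$ has a trim deterministic automaton with initial state $q_0$ and a single final state $q_1$. Let $W$ be its weighted adjacency matrix. The vector $h=(1-W)^{-1}\mathbf 1$ is rational and positive, and $Wh=h-\mathbf1$.

Give a transition from $q$ to $q'$ labelled $a$ the value $p(a)h(q')/h(q)$. The values of the transitions leaving any state have sum less than $1$. Let $s+1\ge2$ be a common denominator of all these values and of $h(q_0)/h(q_1)$. To the transitions leaving each state, assign disjoint subsets of $\{1,\dots,s\}$, whose sizes are $s+1$ times their values. A word on $\{1,\dots,s\}$ then selects at most one path from $q_0$. The words whose path exists and spells an element of $L$ form a zero language $f^{-1}(0)$. Since the factors $h(q')/h(q)$ telescope,
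\[
p(L)=(s+1)\frac{h(q_0)}{h(q_1)}\,\PP(f).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop-realize}
From a rational series $f$ on $\{1,\dots,s\}$ one can compute a matrix $A$ over $\Q\Gamma$ with $b^{(2)}(A)=2^{-s-5}\,\PP(f)$. In particular $\calZ\subseteq\calC(\Gamma,\Q)$.
\end{proposition}

\begin{proof}
Consider the binary \emph{codewords} of length $s+5$
\begin{equation}\label{eq-code}
c_a=0\,0\,1^{a+1}\,0\,1^{s+1-a},\qquad 0\le a\le s.
\end{equation}
Each ends in $1$ and contains $00$ only at its beginning, so two occurrences of codewords never overlap. Replacing one codeword by another therefore neither creates nor destroys any other occurrence. It follows that, given an occurrence in a random $x\in X$, the indices of the subsequent occurrences are independent and uniform in $\{0,\dots,s\}$.

Write $f$ with matrices $M_a$ of size $r$. After adding a coordinate if necessary and changing the basis, we have $\lambda=(1,0,\dots,0)$. For a sequence of rows $v_i=(v_{i,1},\dots,v_{i,r})$ define
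\[
(A_xv)_i=\begin{cases}
(v_{i-1}\gamma,\ v_{i,2},\dots,v_{i,r})&\text{if $c_0$ starts at site $i$ of $x$,}\\
v_i-v_{i-1}M_a&\text{if $c_a$ starts at site $i$, with } a\ge1,\\
v_i-v_{i-1}&\text{otherwise.}
\end{cases}
\]
This defines $A\in M_r(\Q\Gamma)$. Almost surely, the starting sites of $c_0$ divide $\Z$ into finite intervals $[i,i')$, and the system $A_xv=0$ splits over these intervals. Let $w$ be the word of indices of the codewords starting strictly between $i$ and $i'$. On $[i,i')$ the equations say that $v_i=z\lambda$ for a scalar $z$, that the other $v_j$ are determined by $v_i$, and that $zf(w)=0$.

So $\ker A_x$ is an orthogonal sum of lines, one supported on each interval with $f(w)=0$. Therefore $\sum_{i=1}^n\Tr P_x(i,i)$ differs by at most $1$ from the number of such intervals starting in $[1,n]$. The probability that one starts at a given site is $2^{-s-5}\PP(f)$, and \eqref{eq-trace} gives the formula. The last assertion follows from Lemma \ref{lem-normal} by taking direct sums.
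\end{proof}

\section{The set of \texorpdfstring{$\ell^2$}{l2}-Betti numbers of the lamplighter group}\label{sec-main}

We now prove the reverse inclusion. A matrix over $\Q\Gamma$ need not split into finite blocks, so we first find a word at which its nullity splits. We then write nullity as a count of vanishing conditions, plus a correction which involves non-vanishing conditions. The correction will be arranged to depend on short subwords only, and this is what allows us to absorb it.

\subsection{A word at which the nullity splits}

Fix $A\in M_k(\Q\Gamma)$ and $\rho$ as in Section \ref{sec-prelim}, and put $d=2\rho k$. The proof of the next lemma resembles the familiar use of a word of minimal rank in a matrix semigroup.

\begin{lemma}\label{lem-sync}
There is a non-empty binary word $u$ such that
\[
N(xgy)=N(xg)+N(gy)-N(g)
\]
for all binary words $x,g,y$ such that $g$ contains $u$ as a factor.
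\end{lemma}

\begin{proof}
Put $c(x,y)=N(xy)-N(x)-N(y)$. Inside $E(xy)$, the families $E(x)$ and $E(y)$ have disjoint supports, and there are at most $d$ other columns. Hence $0\le c(x,y)\le d$.

For any words $x,z,y$, the relation spaces of $E(xz)$ and $E(zy)$ lie in that of $E(xzy)$ and intersect in that of $E(z)$. Thus $N(xzy)+N(z)\ge N(xz)+N(zy)$. This inequality says that $c$ does not decrease when its first argument is extended to the left, or its second argument to the right.

Choose non-empty words $u_1,u_2$ at which $c$ attains its maximum $c_{\max}$, and let $u=u_1u_2$. For $g=g_1ug_2$ we get
\[
N(xgy)=N(xg_1u_1)+N(u_2g_2y)+c_{\max}.
\]
Compare this with the same identity when $x$, $y$ or both are empty.
\end{proof}

\subsection{Nullity as a count}

Let $e_1,\dots,e_m$ be vectors in some vector space, and let $F$ be a further family of $h\ge1$ vectors. Define $\xi\in\{0,1\}^m$ by setting $\xi_i=1$ if and only if $e_i$ lies in the span of $e_1,\dots,e_{i-1}$. For $t\in\{0,1\}^m$ consider the indexed families
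\[
S_t=\{e_j\mid t_j=0\},\qquad S_{t,i}=\{e_j\mid j<i,\ t_j=0\}\cup\{e_i\}.
\]
We call $t$ \emph{low} if $S_{t,i}$ is linearly dependent for every $i$ with $t_i=1$.

\begin{lemma}\label{lem-lex}
\leavevmode
\begin{enumerate}[a),leftmargin=1cm]
\item A string $t$ is low if and only if $t\le\xi$ in the lexicographic order. Moreover, $t=\xi$ if and only if $t$ is low and $S_t$ is independent.
\item Let $\Phi$ be the number of pairs $(t,j)$, with $t$ low and $1\le j\le h$, such that $S_t\cup S'$ is dependent for every $j$-element subfamily $S'$ of $F$. Let $\Psi=\sum_{i:\,\xi_i=0}(h2^{m-i}-1)$. Then the nullity of $\{e_1,\dots,e_m\}\cup F$ is
\[
\Phi+\Psi-h(2^m-1)+m.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The family $S_\xi$ is a basis of the span of the $e_i$, and $S_{\xi,i}$ is dependent exactly when $\xi_i=1$. In particular $\xi$ is low. Let $t\ne\xi$, and let $i_0$ be the first place where the two strings differ, so that $S_{t,i}=S_{\xi,i}$ for $i\le i_0$. If $t>\xi$, then $t_{i_0}=1$ and $S_{t,i_0}$ is independent, so $t$ is not low. If $t<\xi$, then $t_{i_0}=0$, and the dependent family $S_{t,i_0}$ is contained in $S_t$ and in every $S_{t,i}$ with $i>i_0$. So $t$ is low and $S_t$ is dependent. This proves a).

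Let $\nu$ be the nullity of $F$ modulo the span of the $e_i$. Each $t<\xi$ contributes $h$ pairs to $\Phi$, and $t=\xi$ contributes $\nu$ pairs. Thus $\Phi=h\sum_i2^{m-i}\xi_i+\nu$. The nullity of the whole family is
\[
\sum_i\xi_i+\nu=\Phi-\sum_i\xi_i(h2^{m-i}-1)=\Phi+\Psi-\sum_{i=1}^m(h2^{m-i}-1),
\]
which proves b).
\end{proof}

\subsection{The main theorem}

Together with Lemma \ref{lem-normal}, the following result gives Theorem \ref{thm-A}.

\begin{theorem}\label{thm-main}
We have $\calC(\Gamma,\Q)=\calZ$. The same holds for $\calC(\Gamma,K)$ if $K$ is any field of algebraic numbers stable under conjugation.
\end{theorem}

\begin{proof}
By Proposition \ref{prop-realize}, only the inclusions in $\calZ$ remain. Let $A\in M_k(\Q\Gamma)$. After rescaling, the $A_x$ have integer entries. Let $H\ge1$ bound the squared norms of their columns. By Lemma \ref{lem-Z}, it suffices to prove that $b^{(2)}(A)\in\calZ+\Q$.

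\smallskip
\emph{Step 1: choice of parameters.} Take $u$ as in Lemma \ref{lem-sync}, and define $\kappa>0$ by $2^{-\kappa|u|}=1-2^{-|u|}$. Choose an integer $D\ge2$ with $H^{2k/D}<2^\kappa$, and put $h=d(D-1)$. Let $\ell\ge2\rho$ be a multiple of $|u|$, and call the binary words of length $\ell$ \emph{blocks}. Let $G$ be the set of blocks containing $u$, and $B$ the set of the other blocks. Then $\delta=2^{-\ell}|B|\le2^{-\kappa\ell}$. Put $Q=\lceil H^{2k\ell/D}\rceil$. By the choice of $D$, we can fix $\ell$ so large that
\begin{equation}\label{eq-budget}
2^{3d+1}hQ\,\delta<1.
\end{equation}

\smallskip
\emph{Step 2: reduction to a series.} Divide a long random word into blocks, and apply Lemma \ref{lem-sync} at each block belonging to $G$. The nullity becomes a sum with one term $N(w)-N(w_1)$ for each stretch of consecutive blocks $w=w_1\cdots w_n\in GB^*G$, plus two end terms. The end terms have bounded mean, because $N(w)\le k|w|$ and $\delta<1$. Lemma \ref{lem-folner} therefore gives
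\[
\ell\,b^{(2)}(A)=\sum_{w\in GB^*G}2^{-|w|}\big(N(w)-N(w_1)\big).
\]
Put $N'(w)=N(w)-\sum_iN(w_i)$. The terms $N(w_i)$ contribute geometric series and their derivatives, which have rational sums. Only finitely many $w$ have fewer than $D^2$ blocks. So it remains to prove that
\begin{equation}\label{eq-goal}
\sum_{w\in\Omega}2^{-|w|}N'(w)\in\calZ+\Q,
\end{equation}
where $\Omega$ is the set of words in $GB^*G$ with $n\ge D^2$ blocks.

\smallskip
\emph{Step 3: joints and pieces.} The family $E(w)$ consists of the families $E(w_i)$, which have disjoint supports, and of $d$ \emph{joint columns} at each of the $n-1$ joints between consecutive blocks. Hence $N'(w)$ is the nullity of the joint columns modulo the span $U$ of the $E(w_i)$.

For each block, fix once and for all a maximal independent subfamily of its columns. For a family $S$ of joint columns, let $\Delta(w,S)$ be the Gram determinant of $S$ together with these subfamilies for $w_1,\dots,w_n$. Then $S$ is dependent modulo $U$ if and only if $\Delta(w,S)=0$. A joint column is supported in the two adjacent blocks and is determined by them. By Lemma \ref{lem-gram}, $\Delta$ is therefore a rational series in $(w,S)$, where $S$ is encoded by $d$ bits per block.

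Cut $w\in\Omega$ into $D$ consecutive \emph{pieces}, of which the first $D-1$ have $\lfloor n/D\rfloor$ blocks. Since $n\ge D^2$, every piece has at most $2n/D$ blocks. Let $F$ consist of the $h$ joint columns at the cuts. Let $e_1,\dots,e_m$, where $m=d(n-D)$, be the other joint columns from left to right. Lemma \ref{lem-lex}, applied modulo $U$, gives
\[
N'(w)=\Phi(w)+\Psi(w)-h(2^m-1)+m.
\]
Since $2^d\delta<1$, the terms $-h(2^m-1)+m$ contribute a convergent series with rational sum to \eqref{eq-goal}.

We will treat $\Phi$ and $\Psi$ by decorating each block with the following data:
\begin{itemize}[leftmargin=1cm]
\item a bit telling whether the joint after the block is a cut;
\item three strings of $d$ bits, indexed by the columns of that joint;
\item an element of $\{1,\dots,h\}$, required to be the same on all blocks;
\item a digit in $\{0,\dots,Q-1\}$.
\end{itemize}
Entries which are not used are required to take a default value. The set $Y$ of decorations has $2^{3d+1}hQ$ elements. Give every decorated block the weight $2^{-\ell}$. By \eqref{eq-budget}, the rational language $(G\times Y)(B\times Y)^*(G\times Y)$ has finite weight. So it suffices to exhibit $\Phi(w)$, and then $\Psi(w)$, as the number of decorations of $w$ lying in a fixed zero language.

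The requirement that the cuts be correctly marked defines a zero language. Indeed, it asks for $D-1$ marks and for piece lengths satisfying $n_1=\cdots=n_{D-1}$ and $n_D-n_1\in\{0,\dots,D-1\}$, and each $n_i$ is a rational series. We impose this requirement from now on.

\smallskip
\emph{Step 4: the term $\Phi$.} Let the decoration record a pair $(t,j)$. This pair is counted by $\Phi(w)$ exactly when $\Delta(w,S)=0$ for all $S$ of two kinds: the families $S_{t,i}$ with $t_i=1$, and the families $S_t\cup S'$ with $S'\subseteq F$ and $|S'|=j$. A finite automaton which reads the decorated word together with $S$ can decide whether $S$ is of one of these kinds. By Lemma \ref{lem-zero}b), we obtain a zero language.

\smallskip
\emph{Step 5: the term $\Psi$.} Columns belonging to different pieces have disjoint supports. Therefore the restriction of $\xi$ to a piece is the string which Lemma \ref{lem-lex} attaches to that piece alone. Let the decoration record:
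\begin{itemize}[leftmargin=1cm]
\item an index $i$, by marking the column $e_i$;
\item a pair $(t',j)\in\{0,1\}^{m-i}\times\{1,\dots,h\}$ other than $(0\cdots0,1)$, with $t'$ written on the columns $e_{i+1},\dots,e_m$;
\item a string $t$, indexed by the joint columns inside the piece containing $e_i$, with $t_i=0$;
\item an integer $0\le z<Q^n$, written with $n$ digits in base $Q$.
\end{itemize}
Let $\Delta'$ be defined like $\Delta$, but using only the blocks of the marked piece. It is again a rational series. We require that $t$ be low within that piece, and that
\[
\Delta'(w,S_t)=z+1.
\]
The first condition defines a zero language as in Step 4. The second is an equality of two rational series.

By Lemma \ref{lem-lex}a), these conditions force $t$ to be the restriction of $\xi$, so that $\xi_i=0$. Conversely, for this $t$ the number $\Delta'(w,S_t)$ is the Gram determinant of at most $2k\ell n/D$ independent integer vectors. By Hadamard's inequality, it is an integer between $1$ and $H^{2k\ell n/D}\le Q^n$. So exactly one $z$ works. Each $i$ with $\xi_i=0$ thus accounts for $h2^{m-i}-1$ decorations, and the total is $\Psi(w)$. This proves \eqref{eq-goal}.

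\smallskip
Finally, suppose that $A$ has coefficients in a number field of degree $g$. Replace every entry of every $A_x$ by the $g\times g$ rational matrix of multiplication by that entry. We obtain a matrix over $\Q\Gamma$ whose nullity function is $gN$. By Lemma \ref{lem-folner} we get $g\,b^{(2)}(A)\in\calZ$, and so $b^{(2)}(A)\in\calZ$.
\end{proof}

\section{Real closed fields of \texorpdfstring{$\ell^2$}{l2}-Betti numbers}\label{sec-fields}

Write $\calG=\calG(\Gamma,\Q)=\calZ-\calZ$, and define
\[
\calF=\{x\in\R\mid x\in\calZ+\Q\ \text{ and }\ {-x}\in\calZ+\Q\}.
\]
By Lemma \ref{lem-Z}, $\Q\subseteq\calF\subseteq\calG$ are $\Q$-vector spaces, and $\calF\cap\R^+\subseteq\calZ=\calC(\Gamma,\Q)$. Throughout this section $\K$ denotes either $\calF$ or $\calG$, and $\K[\ii]=\K+\ii\K$. We write $\bn(w)=(|w|_a)_{a\in\Sigma}$ for the vector of letter counts of a word.

\subsection{Series with computable coefficients}

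A computation can be written into a word and checked by a vanishing test. Doing so lowers the weight of the word, but the loss can be made up exactly if the computation is short.

\begin{definition}
A function $\sigma\colon\Sigma^*\to\{0,\pm1\}$ is \emph{tame} if there is an alphabet $Y$, disjoint from $\Sigma$, with the following property. For every $\varepsilon>0$ there are a constant $C$ and a rule inserting at most $\varepsilon|w|+C$ letters of $Y$ into each word $w$, such that the resulting words $\widehat w$ form a zero language, and a finite automaton can read $\sigma(w)$ from $\widehat w$.
\end{definition}

\begin{lemma}\label{lem-tame}
\leavevmode
\begin{enumerate}[a),leftmargin=1cm]
\item Functions computed by finite automata are tame. Tame functions are closed under pointwise products and under composition with letter-to-letter morphisms.
\item If $h\colon\N^\Sigma\to\{0,\pm1\}$ is computable in polynomial time, then $w\mapsto h(\bn(w))$ is tame.
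\item If $\sigma$ is tame on $\Sigma^*$ and $\#\notin\Sigma$, then $w_1\#\cdots w_n\#w_0\mapsto\prod_{i=1}^n\sigma(w_i)$, where $w_0,\dots,w_n\in\Sigma^*$, is tame on $(\Sigma\cup\{\#\})^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) Only products need comment. Insert both sets of letters, using disjoint alphabets, and in each gap of $w$ put those of the first alphabet before those of the second.

b) Fix a deterministic Turing machine, with one tape infinite to the right, which computes $h$ in polynomial time. Write its configurations as words, adding one blank cell at each step. The successor $\tau(C)$ of a configuration $C$ is then given by a transduction. If $C_0,\dots,C_T$ is the run on input $\bn(w)$, put
\[
\widehat w=w\,C_0\$C_1\$\cdots C_T\$.
\]
The number of inserted letters is polynomial in $\log(2+|w|)$, and the output can be read from $C_T$.

Consider the words of this general shape, with $C_0$ an initial configuration whose numerals have no leading zeros, and with $C_T$ the only halting configuration. They form a rational language. Such a word equals $\widehat w$ exactly when the numerals in $C_0$ have the values $|w|_a$ and
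\[
\tau(C_0)\$\cdots\tau(C_{T-1})\$=C_1\$\cdots C_T\$.
\]
Read the two sides as numerals with non-zero digits, as in the classical encoding of the Post correspondence problem by matrices \cite{Pat}. Then all these conditions are equalities of rational series.

c) Take the rule for $\sigma$ corresponding to $\varepsilon$, with its constant $C$. Apply it only to those of $w_1,\dots,w_n$ whose length is at least $C/\varepsilon$. A finite automaton can evaluate $\sigma$ directly on the shorter ones. At most $2\varepsilon|w|$ letters are inserted, and the resulting words form a zero language by Lemma \ref{lem-zero}c).
\end{proof}

\begin{proposition}\label{prop-eval}
Let $\sigma$ be tame, let $p$ be a weight with values in $\K$, and let $R$ be a rational language with $\sum_{w\in R}|p(w)|<\infty$. Then $\sum_{w\in R}\sigma(w)p(w)\in\K$.
\end{proposition}

\begin{proof}
Put $R_s=\{w\in R\mid\sigma(w)=s\}$ for $s\in\{0,\pm1\}$. We first show that
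\begin{equation}\label{eq-claim}
p(R_s)\in\calZ\quad\text{whenever $p$ takes values in $\calZ$ and $p(R)<\infty$}.
\end{equation}
Choose a rational $0<\theta<1$ with $\sum_{w\in R}\theta^{-2|w|}p(w)<\infty$, and an integer $J\ge1$ with $|Y|\theta^J\le1-\theta$. Use the insertion rule for $\varepsilon=1/J$, with an integer constant $C$. Give $a\in\Sigma$ the weight $p(a)/\theta$, each letter of $Y$ the weight $\theta^J$, and a new letter $\diamond$ the weight $\theta$. If $\widehat w$ contains $y(w)$ inserted letters, put $j(w)=|w|+JC-Jy(w)\ge0$.

The word $\widehat w\diamond^{j(w)}$ has weight exactly $\theta^{JC}p(w)$. As $w$ runs through $R_s$, these words form a zero language. It is contained in the rational language obtained from $R$ by inserting letters of $Y$ arbitrarily and appending a power of $\diamond$. The weight of that language is
\[
\frac1{1-\theta}\sum_{w\in R}\theta^{-|w|}p(w)\,(1-|Y|\theta^J)^{-|w|-1}\le\frac1{1-\theta}\sum_{w\in R}\theta^{-2|w|-1}p(w)<\infty.
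\]
Now \eqref{eq-claim} follows from Lemma \ref{lem-Z}.

For the general case, discard the letters of weight zero and replace each other letter $a$ by two letters $a',a''$. Pull back $R$ and $\sigma$ to the doubled alphabet.

If $\K=\calG$, give $a',a''$ weights in $\calZ$ whose difference is $p(a)$. By Lemma \ref{lem-Z}c) we may subtract a common rational number from both, so that their sum is as close to $|p(a)|$ as we like. Multiply $\sigma$ by a factor $-1$ for each doubly primed letter. By \eqref{eq-claim}, our series is a difference of two elements of $\calZ$.

If $\K=\calF$, choose a rational $q(a)$ slightly larger than $|p(a)|$. Give $a'$ and $a''$ the weights $|p(a)|$ and $q(a)-|p(a)|$, both of which lie in $\calZ$. Multiply $\sigma$ by the sign of $p(w)$, and set it to zero on words containing a doubly primed letter. Then \eqref{eq-claim} provides three numbers $z_1,z_0,z_{-1}\in\calZ$, and our series equals $z_1-z_{-1}$. Their sum is the rational number $q(R)$, so each of them lies in $\calF$.
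\end{proof}

Call $c\colon\N^\Sigma\to\Q\cap[-1,1]$ \emph{feasible} if a numerator and a denominator of $c(\bn)$ can be computed in polynomial time. In that case
\begin{equation}\label{eq-digits}
c(\bn)=\sum_{j\ge0}h(\bn,j)2^{-j}
\end{equation}
with $h$ computable in polynomial time and with values in $\{0,\pm1\}$. Indeed, for $j\ge1$ the $j$-th binary digit of a positive fraction $a/b$ is determined by $2^{j-1}a\bmod b$, which is found by repeated squaring.

\begin{corollary}\label{cor-feasible}
If $c$ is feasible and $p\colon\Sigma\to\K[\ii]$ satisfies $\sum_a|p(a)|<\frac12$, then
\[
\sum_{w\in\Sigma^*}c(\bn(w))\,p(w)\in\K[\ii].
\]
\end{corollary}

\begin{proof}
Split each letter into two, which carry the real and imaginary parts of its weight. The absolute values of the new weights have sum less than $1$, and a finite automaton keeps track of the power of $\ii$. Represent the index $j$ in \eqref{eq-digits} by a suffix $\diamond^j$, where $\diamond$ has weight $\frac12$. Apply Lemma \ref{lem-tame} and Proposition \ref{prop-eval} to the real and imaginary parts of the series.
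\end{proof}

\subsection{The field structure}

We use Lagrange's theorem in the following form \cite[\S7.32]{WW}. If $\phi$ is holomorphic near the closed unit disc and $|\phi|<1$ on that disc, then $\phi$ has a unique fixed point in the disc, equal to
\begin{equation}\label{eq-lagrange}
\sum_{n\ge1}\frac1n\,[y^{n-1}]\,\phi(y)^n .
\end{equation}
Here $[y^{n-1}]$ denotes the coefficient of $y^{n-1}$.

\begin{theorem}\label{thm-field}
Both $\calF$ and $\calG$ are real closed fields, stable under $\exp$ and under $\log$ of positive elements.
\end{theorem}

\begin{proof}
Proposition \ref{prop-eval} with $R=\{ab\}$ shows that $\K$ is closed under products. For $0\ne x\in\K$, take $q\in\Q$ with $|1-qx|<1$. Then $x^{-1}=q\sum_n(1-qx)^n\in\K$, using $R=a^*$. So $\K$ is a field.

Let $y_0\in\R$ be algebraic over $\K$, and hence a simple root of some $P\in\K[y]$. Take a small rational $\eta>0$ and a rational $q$ with $|q-y_0|\le\eta^2$. The polynomial
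\[
\phi(y)=y-\frac{P(q+\eta y)}{\eta P'(q)}=\sum_j\phi_jy^j
\]
has coefficients $\phi_j\in\K$ of size $O(\eta)$, and $(y_0-q)/\eta$ is its fixed point in the unit disc. Use the exponents $j$ as letters, with weights $\phi_j$. Then \eqref{eq-lagrange} is a series as in Corollary \ref{cor-feasible}: the coefficient of $w$ is $1/|w|$ if $\sum_jj|w|_j=|w|-1$, and $0$ otherwise. Thus $y_0\in\K$, and $\K$ is real closed.

Corollary \ref{cor-feasible}, with a single letter, shows that $\log(1-x)$ and $\arctan x$ lie in $\K$ when $x\in\K$ and $|x|<\frac12$. Taking repeated square roots, we obtain the logarithm of every positive element. We note for later use that $\pi=16\arctan\frac15-4\arctan\frac1{239}\in\K$.

Since $e^x=(e^{x/n})^n$, it remains to treat $e^x$ for $x\in\K$ with $|x|<\frac1{10}$. The number $5(e^x-1)$ is the fixed point in the unit disc of
\[
\phi(y)=5x+y-5\log(1+y/5)=5x+\sum_{j\ge2}\frac{(-1)^j}{j}\,5^{1-j}y^j,
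\]
and $|\phi|<1$ on that disc. Write $1/j=\sum_ih(j,i)2^{-i}$ for $j\ge1$, as in \eqref{eq-digits}, and put $h(0,i)=0$. Take five letters $a,b,\#,\diamond,\circ$ with respective weights $5x,\frac15,1,\frac12,\frac12$, and let
\[
R=(a\#\ \cup\ bb^*{\diamond^*}\#)^*\,{\circ^*}.
\]
The weight of $R$ converges absolutely, because $5|x|+\frac12<1$.

Define $\sigma_0(a)=1$ and $\sigma_0(b^{j-1}\diamond^i)=(-1)^jh(j,i)$ for $j\ge2$. For $w=w_1\#\cdots w_n\#\circ^i\in R$, put
\[
\sigma(w)=h(n,i)\,\sigma_0(w_1)\cdots\sigma_0(w_n)\quad\text{if } |w|_a=|w|_b+1,
\]
and $\sigma(w)=0$ otherwise. By Lemma \ref{lem-tame}, $\sigma$ is the restriction of a tame function. The factor $a\#$ accounts for the constant term of $\phi$, and the factors $b^{j-1}{\diamond^i}\#$, summed over $i$, account for the coefficient of $y^j$. The total exponent of $y$ is $n+|w|_b-|w|_a$. Hence $\sum_{w\in R}\sigma(w)p(w)$ is the series \eqref{eq-lagrange}, and Proposition \ref{prop-eval} gives $e^x\in\K$.
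\end{proof}

\subsection{Periods and numbers with computable digits}

A \emph{period} \cite{KZ} is a complex number whose real and imaginary parts are absolutely convergent integrals of rational functions over semialgebraic domains, all defined over $\Q$. We use the following theorem of Ayoub \cite[\S2]{Ayo}; see \cite{HMS} for the equivalence of the various definitions of periods. \emph{Every period is an integral $\int_{[0,1]^n}F(z)\,dz$, where $F$ is holomorphic near the closed unit polydisc and algebraic over $\Q(z_1,\dots,z_n)$.}

\begin{theorem}\label{thm-periods}
The field $\calF$ contains every real period, and every number $\sum_{j\in S}2^{-j}$ with $S\subseteq\N$ decidable in polynomial time.
\end{theorem}

\begin{proof}
The second assertion is Proposition \ref{prop-eval} with one letter of weight $\frac12$. For the first, we show that Ayoub's integrals lie in the field $\calF[\ii]$. By Theorem \ref{thm-field} and its proof, this field contains $\overline\Q$ and $\pi$.

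We begin with a function $F$ which is holomorphic near $[0,1]^n$ and is a simple root of a polynomial $P\in\overline\Q[z,y]$. By this we mean that $P(z,F(z))=0$ and $\partial_yP(z,F(z))\ne0$ on the cube. Divide the cube into cubes $z_0+[0,M^{-2}]^n$, where $M$ is a large integer. Each $F(z_0)$ is algebraic. The polynomial
\[
\phi(u,y)=y-M\,\frac{P\big(z_0+M^{-2}u,\ F(z_0)+M^{-1}y\big)}{\partial_yP(z_0,F(z_0))}
\]
has bounded degree, and algebraic coefficients of size $O(1/M)$, uniformly in $z_0$. For $u\in[0,1]^n$, its fixed point in the unit disc is $M\big(F(z_0+M^{-2}u)-F(z_0)\big)$.

Expand \eqref{eq-lagrange}, using the monomials of $\phi$ as letters and their coefficients as weights, and integrate over $u$. A word $w$ whose monomials have product $u_1^{m_1}\cdots u_n^{m_n}y^m$ receives the coefficient
\[
\frac1{|w|\,(m_1+1)\cdots(m_n+1)}
\]
if $m=|w|-1$, and $0$ otherwise. This is a feasible function of $\bn(w)$. By Corollary \ref{cor-feasible}, the integral of $F$ over each small cube lies in $\calF[\ii]$.

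Now let $F$ be as in Ayoub's theorem, defined on an open polydisc of radius greater than $1$. Let $P\ne0$ be a rational polynomial vanishing on its graph, of least degree in $y$. Then $G(z)=\partial_yP(z,F(z))$ is not identically zero. For any $z_0\in[0,1]^n$ we can find a small $v\in\Q[\ii]^n$ such that $G(z_0+\zeta v)\ne0$ for $|\zeta|=1$: choose a complex line through $z_0$, with direction in $\Q[\ii]^n$, on which $G$ has isolated zeros. The same $v$ works for all points near $z_0$. By compactness, we may divide $[0,1]^n$ into finitely many rational cubes, on each of which a single $v$ works. On such a cube, the mean value property gives
\[
F(z)=\frac1\pi\sum_{j=0}^3\int_0^1\frac{F(z+\zeta_j(\tau)v)}{1+\tau^2}\,d\tau,\qquad\zeta_j(\tau)=\ii^j\,\frac{1+\ii\tau}{1-\ii\tau}.
\]
As a function of $(z,\tau)$, each integrand is a simple root of the polynomial obtained from $P(z+\zeta_j(\tau)v,(1+\tau^2)y)$ by clearing a power of $1-\ii\tau$. After an affine change of variables, the first case applies in dimension $n+1$.
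\end{proof}

Theorem \ref{thm-B} is now proved. It contains the following strengthening of \cite[Theorem 4.5]{AC}.

\begin{corollary}\label{cor-AC}
Every sum $\alpha$ of the form \eqref{eq-AC} belongs to $\calF$. Hence $q_0+q_1\alpha\in\calC(\Gamma,\Q)$ for all $q_0,q_1\in\calF$ with $q_0+q_1\alpha\ge0$.
\end{corollary}

\begin{proof}
The expression $p_0(k)+\sum_ip_i(k)d_i^k$ is strictly increasing in $k$ and is at least $k$. We can decide in polynomial time whether it takes the value $j$ by binary search, abandoning an evaluation as soon as it exceeds $j$.
\end{proof}

\begin{remark}
Ara and Claramunt ask whether the numbers $\alpha_L$ which they attach to Boolean combinations of supports of rational series are always algebraic \cite[Question 4.15]{AC}. They are not. The set $L=\{x_1^kx_2^{3^k}\mid k\ge0\}$ is a zero language, and $\alpha_L=\frac18\sum_k2^{-2k-3^{k+1}}$ is transcendental by Roth's theorem.
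\end{remark}

\section{Computability}\label{sec-comp}

Every non-negative computable real number arises from some finitely presented group \cite{Gra14}. Over the lamplighter group there is a quantitative restriction.

\begin{proposition}\label{prop-space}
Every element of $\calG(\Gamma,\Q)$ can be approximated to within $2^{-j}$ by a Turing machine using $O(j)$ tape cells. In particular, some computable real numbers do not belong to $\calG(\Gamma,\Q)$.
\end{proposition}

\begin{proof}
The series in Theorem \ref{thm-A} converges geometrically, so it suffices to enumerate the words of length $O(j)$. All the integers involved have $O(j)$ digits. By the space hierarchy theorem \cite{Sip}, there is a decidable set $S\subseteq\N$ for which the membership of $j$ cannot be decided with $O(j)$ cells. Then $\sum_{j\in S}4^{-j}\notin\calG(\Gamma,\Q)$.
\end{proof}

\begin{theorem}\label{thm-undecidable}
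No algorithm decides whether a given square matrix $A$ over $\Z\Gamma$ has $b^{(2)}(A)=0$. No algorithm decides whether a given element of $\Z\Gamma$ is a zero-divisor.
\end{theorem}

\begin{proof}
Denominators can be cleared, so we work over $\Q\Gamma$. The solutions of an instance of the Post correspondence problem are the non-empty words on which two given morphisms agree. Reading the images as numerals with non-zero digits, we can compute a rational series $f$ whose zeros are these solutions. The matrix of Proposition \ref{prop-realize} has $b^{(2)}(A)>0$ exactly when a solution exists, and this is undecidable \cite{Sip}.

For the second assertion, let $A\in M_k(\Q\Gamma)$. By \eqref{eq-trace} and Lemma \ref{lem-folner}, $b^{(2)}(A)>0$ if and only if $N(w)>0$ for some binary word $w$. Take the codewords $c_0,c_1$ of \eqref{eq-code} with $s=k$. In almost every $x\in X$, each maximal run of adjacent copies of $c_0$ and $c_1$ spells a finite binary word $w$. Use the first $k$ sites of each codeword as the $k$ coordinates attached to its letter. Let $B_x$ be the scalar band matrix which has the columns of $E(w)$ at the corresponding sites of each run, and zero columns elsewhere. Let $\Pi_x$ be the diagonal projection onto the sites carrying a column of some $E(w)$. These rules are local, so they define $B,\Pi\in\Q\Gamma$.

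Put $a=B^*B+1-\Pi$. The kernel of $a_x$ is the orthogonal sum, over the runs, of the relation spaces of the families $E(w)$. If $N$ vanishes identically, then $a$ is injective on $\ell^2(\Gamma)$. Being self-adjoint, it is then not a zero-divisor on either side. Otherwise, some finitely supported rational vector $v\ne0$ lies in $\ker a_x$ for all $x$ in a cylinder set $U$. Let $a'_x$ have as its $j$-th column the $j$-th translate of $v$ if $x$ lies in the corresponding translate of $U$, and zero otherwise. Then $0\ne a'\in\Q\Gamma$ and $aa'=0$. So $a$ is a zero-divisor if and only if $b^{(2)}(A)>0$.
\end{proof}

We end with the point which our methods leave open. We have shown that
\[
\calF\cap\R^+\subseteq\calC(\Gamma,\Q)\subseteq\calG(\Gamma,\Q)\cap\R^+,
\]
and Ara and Claramunt note that no group is known for which the analogue of the second inclusion is strict \cite[Remark 4.14]{AC}. By Theorem \ref{thm-main} and Lemma \ref{lem-Z}, both inclusions are equalities if and only if the following question has a positive answer.

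\begin{question}\label{q-final}
Does $1-\PP(f)$ belong to $\calZ$ for every rational series $f$?
\end{question}

In Step 5 of the proof of Theorem \ref{thm-main}, we certified that an integer is non-zero by writing down its digits. This was possible because the integer depended on a small fraction of the word. For a series depending on the whole word, the same certificate is in general too long.

\end{document}
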